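\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\p}{\mathrm{P}}
\newcommand{\np}{\mathrm{NP}}
\newcommand{\conp}{\mathrm{coNP}}
\newcommand{\ph}{\mathrm{PH}}
\newcommand{\bh}{\mathrm{BH}}
\newcommand{\diff}{\mathrm{DIFF}}
\newcommand{\codiff}{\mathrm{coDIFF}}
\newcommand{\fpnp}{\mathrm{FP}^{\mathrm{NP}}}
\newcommand{\sig}[1]{\Sigma^p_{#1}}
\newcommand{\ptt}[2]{\mathrm{P}^{#1}_{#2\text{-}\mathrm{tt}}}
\newcommand{\avoid}{\textsc{Avoid}}
\newcommand{\find}{\textsc{Find}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\tup}[1]{\langle #1\rangle}
\newcommand{\sd}{\mathbin{\triangle}}

\title{One NP Query versus Two:\\
A Complete Collapse of the Polynomial Hierarchy}
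\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $k\geq 2$, the polynomial hierarchy is known to collapse to $\sig{k}$
if two queries to $\sig{k}$ are no more powerful than one. For $k=1$, the
known collapses stop at classes such as $\mathrm{S}_2^p$ and
$\mathrm{ZPP}^{\np[1]}$. We prove that if $\p^{\np[1]}=\p^{\np[2]}$ then
$\ph=\p^{\np[1]}$. This is the deepest collapse of its kind, since the
converse is trivial. We then obtain an improved collapse for $m$ versus
$m+1$ parallel queries to NP.
\end{abstract}

\section{Introduction}

We cannot prove that a second question to an NP oracle is ever useful. What
we can do is determine which other open problems would be settled if it
were not. The best answer one could hope for is an equivalence: the second
question is useless exactly when one question already decides everything
in the polynomial hierarchy. This paper proves that equivalence.

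Write $\p^{\mathcal C[j]}$ for the class of sets decidable in polynomial
time with at most $j$ queries to a set in $\mathcal C$. Hemaspaandra,
Hemaspaandra, and Hempel~\cite{HHH99} proved that, for $k>2$,
\begin{equation}\label{e:hhh}
\p^{\sig{k}[1]}=\p^{\sig{k}[2]}\ \Rightarrow\ \sig{k}=\Pi^p_k=\ph .
\end{equation}
Buhrman and Fortnow~\cite{BF99} added the case $k=2$. They also gave an
oracle relative to which (\ref{e:hhh}) fails for $k=1$. That oracle leaves
open whether, at $k=1$, the hierarchy must still fall to the class
$\p^{\np[1]}$ named in the hypothesis.

The case $k=1$, known as the two queries problem, has a long history.
Kadin~\cite{Kad88} showed that $\p^{\np[1]}=\p^{\np[2]}$ implies
$\conp\subseteq\np/\mathrm{poly}$, and so collapses PH to its third level.
Chang and Kadin~\cite{CK96} and Beigel, Chang, and Ogihara~\cite{BCO93}
lowered the collapse into the boolean hierarchy over $\sig{2}$. From the
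same hypothesis, Buhrman and Fortnow~\cite{BF99} derived
$\p^{\np}=\p^{\np[1]}$ and $\ph=\mathrm{BPP}^{\np[1]}$, and Fortnow, Pavan,
and Sengupta~\cite{FPS08} derived $\ph=\mathrm{S}_2^p$. Chang and
Purini~\cite{CP08} placed PH in $\mathrm{ZPP}^{\np[1]}$, with success
probability just under $1/2$, and Selvam~\cite{Sel13} placed it in
$\mathrm{MA}/1$. To our knowledge, even $\ph=\p^{\np}$ has not been derived
without a further unproven assumption.

We prove that
\[
\p^{\np[1]}=\p^{\np[2]}\ \Rightarrow\ \ph=\p^{\np[1]}.
\]
As a consequence the hypothesis gives $\ph\subseteq\np/1\cap\conp/1$. So
(\ref{e:hhh}) does hold at $k=1$ up to a single bit of advice, and by the
oracle just mentioned no relativizing proof can remove that bit.

The main step is of independent interest. We show that any collapse of the
boolean hierarchy over NP yields a deterministic polynomial-time algorithm,
with an NP oracle, for finding a string outside the range of a
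length-increasing circuit.

The last section treats $m$ versus $m+1$ parallel queries to NP. There we
lower the best previous collapse~\cite{HHH98,RW01} by one level of the
boolean hierarchy over $\sig{2}$. This brings the case $k=1$ into line with
the collapse known for $k\geq2$.

\section{Simple Case}\label{s:simple}

We work with Kadin's easy-hard technique~\cite{Kad88}. In that technique an
unsatisfiable formula either has a short refutation, and is easy, or can
serve as advice, and is hard. Deciding whether a hard formula exists is a
$\sig{2}$ question. We never ask it. Instead we run a search that succeeds
if all the formulas it meets are easy, and that otherwise stops at a hard
one.

\begin{theorem}\label{t:main}
If $\p^{\np[1]}=\p^{\np[2]}$, then $\ph=\p^{\np[1]}$.
\end{theorem}

Theorem~\ref{t:main} follows from Theorem~\ref{t:delta} below, which derives
$\ph=\p^{\np}$ from the same hypothesis, together with the theorem of
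Buhrman and Fortnow~\cite{BF99} that
$\p^{\np[1]}=\p^{\np[2]}$ implies $\p^{\np}=\p^{\np[1]}$.

We encode boolean formulas so that substituting a constant for a variable
never increases the length. Let $\Phi_n$ be the set of formulas of length at
most $n$, and let $U_n$ be the set of its unsatisfiable members. If $G$ has
a variable, $G[0]$ and $G[1]$ are the results of setting its first variable.
A \emph{SAT circuit for length $n$} is a circuit that decides satisfiability
for all (suitably padded) members of $\Phi_n$. The characteristic function
of a set $L$ is $\chi_L$, and $\epsilon$ is the empty string. We freely use
the fact that an NP oracle can find witnesses by prefix search.

The next definition records what we need from the easy-hard technique. This
section needs only $m=1$, but allowing any $m$ lets us reuse the lemmas
later.

\begin{definition}\label{d:ladder}
Let $m\geq1$. A \emph{ladder of height $m$} consists of sets of strings
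$A_{n,0},\dots,A_{n,m}$ for each $n$, and a set $E_n(\sigma)\subseteq\Phi_n$
for each $n$ and each string $\sigma$, with the properties below. We call
$\sigma\in A_{n,j}$ \emph{advice of order $j$ for length $n$}, and think of
$E_n(\sigma)$ as the formulas that it refutes.
\begin{enumerate}
\item[(L1)] Advice for length $n$ has length polynomial in $n$. The set
$\{\tup{1^n,j,\sigma}\mid\sigma\in A_{n,j}\}$ is in coNP, and
$\{\tup{1^n,\sigma,F}\mid F\in E_n(\sigma)\}$ is in NP. Also
$A_{n,0}=\{\epsilon\}$, and $A_{n,j+1}\neq\emptyset$ implies
$A_{n,j}\neq\emptyset$.
\item[(L2)] If $\sigma\in A_{n,j}$, then $E_n(\sigma)\subseteq U_n$.
\item[(L3)] Some $\fpnp$ function, given $1^n$, $j<m$, $\sigma\in A_{n,j}$,
and $K\in U_n-E_n(\sigma)$, returns a member of $A_{n,j+1}$.
\item[(L4)] If $\sigma\in A_{n,m}$, then $E_n(\sigma)=U_n$. There is a
polynomial $s$ such that, whenever $A_{n,m}\neq\emptyset$, some SAT circuit
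for length $n$ has size at most $s(n)$.
\end{enumerate}
\end{definition}

Properties (L2)--(L4) give the following at once.
\begin{equation}\label{e:complete}
\text{If $\sigma\in A_{n,j}$, and $j=m$ or $A_{n,j+1}=\emptyset$, then
$E_n(\sigma)=U_n$.}
\end{equation}

Our first lemma is a constructive form of Buhrman and Fortnow's
dichotomy~\cite{BF99}: under the hypothesis, at each length either all
unsatisfiable formulas have short refutations or SAT has small circuits.
The idea of passing to a hard formula whose self-reductions are easy is
theirs.

\begin{lemma}\label{l:one}
If $\p^{\np[1]}=\p^{\np[2]}$, then there is a ladder of height~$1$.
\end{lemma}

\begin{proof}
Let $T$ be the set of triples $\tup{G,K,F}$ of formulas such that $G$ is
satisfiable, or $K$ is unsatisfiable and $F$ is satisfiable. Two queries
decide $T$: ask about $G\vee K$, and then ask about $G$ if the answer was
yes and about $F$ if it was no. So one query decides $T$. Let $b(X)$ be the
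output of the one-query machine on input $X$ when its query is answered no.
Let $H$ be the set of $X$ for which the true answer is yes and that answer
changes the output. Then $b$ is computable in polynomial time, $H\in\np$,
and
\[
\chi_T(X)=b(X)\oplus\chi_H(X).
\]
For $v\in\bits$, call $X$ \emph{$v$-certified} if $X\in H$ and
$b(X)\oplus1=v$. This is an NP property, and it implies $\chi_T(X)=v$.
Define three subsets of $\Phi_n$.
\begin{itemize}
\item $G\in E^1$ if $\tup{G,K,F}$ is $0$-certified for some $K,F\in\Phi_n$.
\item $G\in E^2$ if $G$ has no variables and is false, or $G$ has a variable
and $G[0],G[1]\in E^1$.
\item $K\in E^3$ if $\tup{G,K,F}$ is $1$-certified for some $G\in E^2$ and
$F\in\Phi_n$.
\end{itemize}
Each is an NP condition on $1^n$ and the formula. If $G$ is satisfiable then
$\tup{G,K,F}\in T$. So $E^1\subseteq U_n$, and hence $E^2\subseteq U_n$. If
$G$ is unsatisfiable and $K$ is satisfiable then $\tup{G,K,F}\notin T$. So
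$E^3\subseteq U_n$.

Put $A_{n,0}=\{\epsilon\}$, $E_n(\epsilon)=E^1\cup E^3$, and
\begin{align*}
A_{n,1}&=\{\tup{G,K}\mid G,K\in U_n\text{ and }\tup{G,K,F}\notin H
\text{ for all }F\in\Phi_n\},\\
E_n(\tup{G,K})&=\{F\in\Phi_n\mid b(\tup{G,K,F})=0\}.
\end{align*}
For all other strings $\sigma$ let $E_n(\sigma)=\emptyset$. Property (L1) is
clear. If $\tup{G,K}\in A_{n,1}$ and $F\in\Phi_n$, then $b(\tup{G,K,F})$
equals $\chi_T(\tup{G,K,F})$, which is $1$ exactly when $F$ is satisfiable.
This gives (L4) and completes (L2).

For (L3), let $K\in U_n-E_n(\epsilon)$. Start with $G=K$. As long as $G$ has
a variable and one of $G[0],G[1]$ lies outside $E^1$, replace $G$ by that
formula. This takes polynomial time with an NP oracle. Throughout,
$G\in U_n-E^1$, and at the end also $G\in E^2$. Now let $F\in\Phi_n$. The
triple $\tup{G,K,F}$ is not $0$-certified, because $G\notin E^1$. It is not
$1$-certified, because $G\in E^2$ and $K\notin E^3$. So it is not in $H$.
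Thus $\tup{G,K}\in A_{n,1}$.
\end{proof}

Two further ideas are needed. The first concerns the range avoidance
problem \avoid: given a circuit with more outputs than inputs, find a string
of the output length that is outside its range. We use the tree of
Goldreich, Goldwasser, and Micali~\cite{GGM86}. Such trees have been applied
to the weak pigeonhole principle and to \avoid\ by Paris, Wilkie, and
Woods~\cite{PWW88}, Je\v{r}\'abek~\cite{Jer04}, and Korten~\cite{Kor21}, and
more recently in~\cite{CHR24,Li24}. Searching a tree of exponential size in
the natural way takes $\sig{2}$ queries. Our contribution is to ask, in
place of each such query, the NP question of whether a short refutation
exists. If this substitution ever blocks the search, the place where it does
so is a hard formula.

The second idea is to consult two lengths. A solution to \avoid\
derandomizes an algorithm that learns SAT circuits for length $n$, provided
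that small SAT circuits also exist for a larger length $N$. If the learner
fails, we do not find out which length lacks circuits. We do not need to:
at one of the two lengths all unsatisfiable formulas are easy, so we can
accept refutations from both.

\begin{lemma}\label{l:avoid}
If there is a ladder of any height $m$, then \avoid\ can be solved in
$\fpnp$.
\end{lemma}

\begin{proof}
First let the input be a circuit $C:\bits^a\to\bits^{2a}$ with $a\geq1$.
Write $C(z)=C_0(z)C_1(z)$, where both halves have length $a$. Extend the
notation to all bit strings by $C_\epsilon(z)=z$ and
$C_{cq}(z)=C_q(C_c(z))$, for a bit $c$ and a string $q$. For $u\in\bits^a$,
let $D(u)$ be the complement of the first bit of $C_u(u)$.

View the strings $p$ of length at most $a$ as the nodes of a binary tree.
Say that $z\in\bits^a$ \emph{fits} $p$ if, for all $q\in\bits^{a-|p|}$, the
first bit of $C_q(z)$ is $D(pq)$. We have three facts.
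\begin{enumerate}
\item[(a)] No $z$ fits the root $\epsilon$, as one sees by taking $q=z$.
\item[(b)] If $|p|=a$, then the string of $a$ copies of $D(p)$ fits $p$.
\item[(c)] If $z_0$ fits $p0$, $z_1$ fits $p1$, and $C(z)=z_0z_1$, then $z$
fits $p$. This holds because $C_{cq}(z)=C_q(z_c)$.
\end{enumerate}
Fitting is a coNP property of $\tup{C,p,z}$. So we can compute in polynomial
time a formula $\psi_{p,z}$ that is unsatisfiable exactly when $z$ fits $p$.
Choose $n$, polynomial in the size of $C$, such that all these formulas lie
in $\Phi_n$.

The algorithm keeps advice $\sigma\in A_{n,j}$, starting from
$\sigma=\epsilon$ and $j=0$, and works in passes. Call a node $p$
\emph{settled} if $\psi_{p,z}\in E_n(\sigma)$ for some $z\in\bits^a$. One NP
query tells whether a node is settled. By (a) and (L2), the root is not. A
pass starts at the root and moves to an unsettled child for as long as there
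is one. After at most $a$ moves it stops at an unsettled node $p$.
\begin{enumerate}
\item Suppose $p$ is a leaf. Let $z$ be the string from (b). Then
$\psi_{p,z}\in U_n-E_n(\sigma)$.
\item Otherwise both children of $p$ are settled. Use the oracle to find
$z_0$ and $z_1$ with $\psi_{p0,z_0},\psi_{p1,z_1}\in E_n(\sigma)$. By (L2),
$z_0$ fits $p0$ and $z_1$ fits $p1$. Ask whether $z_0z_1$ is in the range of
$C$. If it is not, output it and halt. If it is, find $z$ with
$C(z)=z_0z_1$. By (c), and since $p$ is unsettled,
$\psi_{p,z}\in U_n-E_n(\sigma)$.
\end{enumerate}
So a pass either solves the instance or produces a member of
$U_n-E_n(\sigma)$. In the second event $j<m$ by (L4). We then use (L3) to
replace $\sigma$ by advice of order $j+1$, and begin a new pass. There are
at most $m+1$ passes.

It remains to handle other output lengths, which is standard~\cite{Kor21}.
The case of no inputs is trivial, and by discarding outputs we may assume
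that the input is $B:\bits^a\to\bits^{a+1}$. Let $B^1=B$. Let
$B^{i+1}(z)=B(u)v$, where $B^i(z)=uv$ and $|u|=a$. Suppose that $wv$, with
$|w|=a+1$, is outside the range of $B^{i+1}$. Either $w$ is outside the
range of $B$, or the oracle finds $u$ with $B(u)=w$, and then $uv$ is
outside the range of $B^i$. So it suffices to avoid the range of $B^a$,
which has $2a$ outputs.
\end{proof}

We use \avoid\ through the following result.

\begin{theorem}[Korten {\cite[Section~3.2]{Kor21}}]\label{t:korten}
The following task reduces in polynomial time to \avoid. Given $1^S$, output
a list $R$ of $S$-bit strings such that, for every circuit with $S$ inputs
and at most $S$ gates, the fraction of $R$ that it accepts is within $1/S$
of the fraction of $\bits^S$ that it accepts.
\end{theorem}

The next proof is the halving algorithm of Bshouty et al.~\cite{BCG96}, with
sampling done by Valiant--Vazirani isolation~\cite{VV86}. Hirsch and
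Volkovich~\cite{HV26} use a related derandomization under the global
assumption $\np\subseteq\p/\mathrm{poly}$. We give the details because we
may assume circuits at only two lengths.

\begin{lemma}\label{l:find}
Suppose there is a ladder of height $m$. Then there are a polynomial $N$,
with $N(n)\geq n$, and an $\fpnp$ procedure \find\ that on input $1^n$
either outputs a SAT circuit for length $n$ or reports failure. It does not
fail if $A_{n,m}$ and $A_{N(n),m}$ are both nonempty.
\end{lemma}

\begin{proof}
Let $s$ be as in (L4). Say that a string $w$ \emph{solves} $F\in\Phi_n$ if
$w$ encodes a circuit that on input $F$ outputs a satisfying assignment of
$F$. This can be tested in polynomial time. By self-reducibility there is a
polynomial $e=e(n)\geq1$ such that, if some SAT circuit for length $n$ has
size at most $s(n)$, then some $w\in\bits^e$ solves every satisfiable member
of $\Phi_n$.

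For a list $\Lambda$ of members of $\Phi_n$, let $V(\Lambda)$ be the set of
$w\in\bits^e$ that solve every formula on the list. Let $h$ range over the
affine maps from $\mathrm{GF}(2)^e$ to $\mathrm{GF}(2)^{e+1}$, each
described by $(e+1)^2$ bits. For $1\leq t\leq e+1$, let $h_t(w)$ be the
first $t$ bits of $h(w)$. Let $\mathrm{pick}(\Lambda,t,h)$ be the
lexicographically least $w\in V(\Lambda)$ with $h_t(w)=0^t$, if there is
one. For lists of at most $e$ formulas, both $\mathrm{pick}$ and the
predicate
\begin{equation}\label{e:test}
\text{``$\mathrm{pick}(\Lambda,t,h)$ exists and solves $F$''}
\end{equation}
are computable in time polynomial in $n$ with a SAT oracle. Let the
polynomial $N=N(n)\geq n$ bound the lengths of the queries in these
computations.

If some SAT circuit for length $N$ has size at most $s(N)$, we can
substitute it for the oracle. Hence there is a polynomial
$S=S(n)\geq\max\{17,(e+1)^2\}$ such that, whenever $A_{N,m}\neq\emptyset$,
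for all fixed $\Lambda$, $t$, and $F$ the predicate (\ref{e:test}) is
computed from $h$ by a circuit with at most $S$ gates.

The procedure \find\ first computes the list $R$ for $1^S$, using
Lemma~\ref{l:avoid} and Theorem~\ref{t:korten}. It reads the first $(e+1)^2$
bits of each member of $R$ as a map $h$. Starting with the empty list
$\Lambda$, it then performs up to $e+1$ rounds of the following steps.
\begin{enumerate}
\item Compute the set $W$ of all values $\mathrm{pick}(\Lambda,t,h)$ with
$1\leq t\leq e+1$ and $h\in R$.
\item Ask the oracle whether some satisfiable $F\in\Phi_n$ is solved by no
member of $W$.
\item If not, halt and output the circuit that accepts a formula exactly
when some member of $W$ solves it. If so, find such an $F$ and append it to
$\Lambda$.
\end{enumerate}
If no round halts, \find\ reports failure. It runs in polynomial time, and
any circuit it outputs is correct.

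Now assume that $A_{n,m}$ and $A_{N,m}$ are nonempty. Then $V(\Lambda)$ is
never empty. Consider a round that appends $F$, and let $V=V(\Lambda)$ at
the start of that round. We claim that fewer than half of the members of $V$
solve $F$.

Suppose otherwise. Choose $t$ with $2|V|\leq2^t<4|V|$, so that
$1\leq t\leq e+1$. Fix $w\in V$ and let $h$ be uniformly random. By pairwise
independence, the probability that $w$ is the only member of $V$ that $h_t$
maps to $0^t$ is at least
\[
2^{-t}-|V|\,2^{-2t}\ \geq\ 2^{-t-1}\ >\ \frac1{8|V|}.
\]
These events are disjoint for distinct $w$. Summing over the $w\in V$ that
solve $F$ shows that (\ref{e:test}) holds with probability greater than
$1/16$. It is computed by a circuit with at most $S$ gates, and $1/S<1/16$,
so it holds for some $h\in R$. Then some member of $W$ solves $F$, contrary
to the choice of $F$. This proves the claim.

Thus each round that does not halt removes more than half of $V(\Lambda)$.
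As $V(\Lambda)$ starts with $2^e$ members and never becomes empty, one of
the $e+1$ rounds halts.
\end{proof}

\begin{theorem}\label{t:delta}
If $\p^{\np[1]}=\p^{\np[2]}$, then $\ph=\p^{\np}$.
\end{theorem}

\begin{proof}
Take the ladder from Lemma~\ref{l:one}, and let $L\in\sig{2}$. There are
polynomial-time computable formulas $\varphi_{x,y}$, where $y$ ranges over
strings of a length polynomial in $|x|$, such that $x\in L$ exactly when
some $\varphi_{x,y}$ is unsatisfiable. On input $x$, choose $n$, polynomial
in $|x|$, such that all $\varphi_{x,y}$ lie in $\Phi_n$. Let $N=N(n)$ and
run $\find(1^n)$.
\begin{enumerate}
\item If it returns a circuit, accept exactly when that circuit rejects some
$\varphi_{x,y}$. This takes one NP query.
\item If it fails, accept exactly when some $\varphi_{x,y}$ lies in
$E_n(\epsilon)\cup E_N(\epsilon)$. This also takes one NP query.
\end{enumerate}
The first case is clearly correct. In the second, $A_{n,1}$ or $A_{N,1}$ is
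empty by Lemma~\ref{l:find}. So by (\ref{e:complete}) one of $E_n(\epsilon)$
and $E_N(\epsilon)$ contains $U_n$. By (L2), neither contains a satisfiable
formula. The second case is therefore correct as well.

Hence $\sig{2}\subseteq\p^{\np}\subseteq\Pi^p_2$, and so
$\ph=\sig{2}=\p^{\np}$.
\end{proof}

Three remarks close this section. First, Theorem~\ref{t:main} and the cases
$k\geq2$ of (\ref{e:hhh}) combine into one statement for all levels.

\begin{corollary}\label{c:allk}
For every $k\geq1$, $\p^{\sig{k}[1]}=\p^{\sig{k}[2]}$ if and only if
$\ph=\p^{\sig{k}[1]}$.
\end{corollary}

Thus a bounded query hierarchy that collapses to one query always takes PH
down with it. This is the one-query case of a question discussed
in~\cite{HHH99} and attributed there to~\cite[Problem~4]{HRZ95}.

Second, we obtain the conclusion of (\ref{e:hhh}) at $k=1$ with one advice
bit per input length. This improves the bound $\ph\subseteq\mathrm{MA}/1$
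of~\cite{Sel13}.

\begin{corollary}\label{c:onebit}
If $\p^{\np[1]}=\p^{\np[2]}$, then $\ph\subseteq\np/1\cap\conp/1$.
\end{corollary}

\begin{proof}
Buhrman, Chang, and Fortnow~\cite{BCF03} proved that $\conp\subseteq\np/1$
if and only if $\ph\subseteq\mathrm{DP}$, where DP is the class of
differences of two NP sets. Since $\p^{\np[1]}\subseteq\mathrm{DP}$,
Theorem~\ref{t:main} gives $\conp\subseteq\np/1$. Let $L\in\ph$. By
Theorem~\ref{t:main} we can write $\chi_L=b\oplus\chi_H$, as in
Lemma~\ref{l:one}. On input $x$, run an NP algorithm for $H$ if $b(x)=0$,
and an $\np/1$ algorithm for $\overline H$ if $b(x)=1$. So $L\in\np/1$, and
the same argument applies to $\overline L$.
\end{proof}

Third, one might expect Lemma~\ref{l:avoid} to find advice of the highest
existing order, which would make Lemma~\ref{l:find} unnecessary. It need
not. Its algorithm climbs the ladder only when it runs into an unrefuted
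formula, and it may well finish without meeting one. What we can detect is
the top rung, because small circuits can be learned. This is why the next
section saves exactly one level.

\section{General Case}\label{s:general}

We now compare $m$ with $m+1$ parallel queries. Lemmas~\ref{l:avoid}
and~\ref{l:find} carry over unchanged, and two things are different. The
ladder must be built so that a single hard formula removes a whole query,
whatever output the machine gives when all answers are no. And the rungs
below the top must be handled by $\sig{2}$ queries. For the latter we use a
mind-change argument in the style of~\cite{BCO93,HHH98,RW01}.

\begin{definition}
Let $\mathcal C$ and $\mathcal D$ be classes of sets.
\begin{enumerate}
\item $\ptt{\mathcal C}{m}$ is the class of sets decidable in polynomial
time with $m$ parallel queries to a set in $\mathcal C$.
\item $\diff_0(\mathcal C)=\{\emptyset\}$, and
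$\diff_{r+1}(\mathcal C)=\{L_1-L_2\mid L_1\in\mathcal C,\
L_2\in\diff_r(\mathcal C)\}$. The complements of the sets in
$\diff_r(\mathcal C)$ form $\codiff_r(\mathcal C)$.
\item $\bh=\bigcup_r\diff_r(\np)$ is the boolean hierarchy over NP. It is
the closure of NP under boolean operations~\cite{CGH88}.
\item $\mathcal C\sd\mathcal D$ is the class of symmetric differences of a
set in $\mathcal C$ and a set in $\mathcal D$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:general}
For every $m\geq1$, if $\ptt{\np}{m}=\ptt{\np}{(m+1)}$, then
\[
\ph=\ptt{\np}{m}\sd\diff_{m-1}(\sig{2}).
\]
\end{theorem}

To compare this with earlier work, recall two
results~\cite{CGH88,KSW87}. For every $r\geq1$,
\[
\diff_r(\np)\cup\codiff_r(\np)\subseteq\ptt{\np}{r}\subseteq
\diff_{r+1}(\np)\cap\codiff_{r+1}(\np),
\]
and if $\diff_r(\np)$ is closed under complementation then it equals BH. So
the hypothesis of Theorem~\ref{t:general} implies
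\begin{equation}\label{e:bh}
\bh=\ptt{\np}{m}=\diff_{m+1}(\np)=\codiff_{m+1}(\np).
\end{equation}
The strongest link we know of from the boolean to the polynomial hierarchy
is due to Hemaspaandra, Hemaspaandra, and Hempel~\cite{HHH98} and to Reith
and Wagner~\cite{RW01}. It says that, for $r,k\geq1$,
\begin{equation}\label{e:link}
\diff_r(\sig{k})=\codiff_r(\sig{k})\ \Rightarrow\
\ph=\diff_r(\sig{k})\sd\diff_{r-1}(\sig{k+1}).
\end{equation}
Together, (\ref{e:bh}) and (\ref{e:link}) give
$\ph=\ptt{\np}{m}\sd\diff_m(\sig{2})$. Theorem~\ref{t:general} lowers the
last index by one.

For $k\geq2$ the same saving comes from the downward collapse
of~\cite{HHH05}, which states that $\ptt{\sig{k}}{m}=\ptt{\sig{k}}{(m+1)}$
implies $\diff_m(\sig{k})=\codiff_m(\sig{k})$. That route is closed to
relativizing proofs at $k=1$, already for $m=1$~\cite{BF99}. Combining
Theorem~\ref{t:general} with~\cite{HHH05} and (\ref{e:link}) gives a
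statement with no excluded level.

\begin{corollary}
For all $k,m\geq1$, if $\ptt{\sig{k}}{m}=\ptt{\sig{k}}{(m+1)}$, then
$\ph=\ptt{\sig{k}}{m}\sd\diff_{m-1}(\sig{k+1})$.
\end{corollary}

We begin the proof of Theorem~\ref{t:general} by building the ladder.

\begin{lemma}\label{l:many}
Let $m\geq1$. If $\ptt{\np}{m}=\ptt{\np}{(m+1)}$, then there is a ladder of
height $m$.
\end{lemma}

\begin{proof}
Let $T$ be the set of tuples $\tup{X_1,\dots,X_{2m+1}}$ of formulas such
that some $X_i$ is satisfiable and the least such $i$ is odd. Then
$T\in\bh$, so by (\ref{e:bh}) some machine decides $T$ with $m$ parallel
queries to an NP set.

We put this machine in the usual mind-change form. On input $X$, let
$\mathrm{out}(Q)$ be its output when exactly the queries in the set $Q$ are
answered yes, and let $b(X)=\mathrm{out}(\emptyset)$. For $1\leq r\leq m$,
put $X$ in $H_r$ if there is a chain
$\emptyset=Q_0\subset Q_1\subset\dots\subset Q_r$ of sets of queries, all of
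whose members are in the oracle, along which $\mathrm{out}$ changes at every
step. Then $H_1\supseteq\dots\supseteq H_m$ are NP sets. Let $c(X)$ be the
number of them that contain $X$. A longest such chain ends with the correct
output, since otherwise the set of all queries in the oracle could be
appended to it. Hence
\[
\chi_T(X)\equiv b(X)+c(X)\pmod 2.
\]

Fix $n$. A \emph{completion} of a sequence of members of $\Phi_n$ is a
$(2m+1)$-tuple of members of $\Phi_n$ that begins with that sequence. Advice
of order $j$ will be a sequence of $2j$ formulas. Let
$A_{n,0}=\{\epsilon\}$. For $j<m$, let $A_{n,j+1}$ consist of the sequences
$(\sigma,G,K)$ such that $\sigma\in A_{n,j}$, both $G$ and $K$ are in $U_n$,
and no completion of $(\sigma,G,K)$ lies in $H_{m-j}$. These are coNP
conditions. For $\sigma\in A_{n,j}$, all formulas in $\sigma$ are
unsatisfiable, and
\begin{equation}\label{e:cap}
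c(X)\leq m-j\quad\text{for every completion $X$ of $\sigma$.}
\end{equation}

For a sequence $\sigma$ of $2m$ members of $\Phi_n$, let
$E_n(\sigma)=\{F\in\Phi_n\mid b(\tup{\sigma,F})=0\}$. If
$\sigma\in A_{n,m}$ and $F\in\Phi_n$, then $c(\tup{\sigma,F})=0$ by
(\ref{e:cap}). So $b(\tup{\sigma,F})=\chi_T(\tup{\sigma,F})$, which is $1$
exactly when $F$ is satisfiable. This gives (L4), and (L2) for $j=m$.

Now let $\sigma$ be a sequence of $2j$ members of $\Phi_n$ with $j<m$, and
put $r=m-j$. Call a completion $X$ of $\sigma$ \emph{$v$-certified} if
$X\in H_r$ and $b(X)+r\equiv v\pmod2$. Define three subsets of $\Phi_n$.
\begin{itemize}
\item $G\in E^1$ if some completion of $(\sigma,G)$ is $0$-certified.
\item $G\in E^2$ if $G$ has no variables and is false, or $G$ has a variable
and $G[0],G[1]\in E^1$.
\item $K\in E^3$ if, for some $G\in E^2$, some completion of $(\sigma,G,K)$
is $1$-certified.
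\end{itemize}
Let $E_n(\sigma)=E^1\cup E^3$. For strings $\sigma$ of any other form let
$E_n(\sigma)=\emptyset$. Then (L1) holds.

Suppose that $\sigma\in A_{n,j}$. By (\ref{e:cap}), a $v$-certified
completion $X$ has $c(X)=r$, and hence $\chi_T(X)=v$. If $G$ is satisfiable,
then in any completion of $(\sigma,G)$ the first satisfiable formula is in
position $2j+1$, so the completion is in $T$. Therefore $E^1\subseteq U_n$
and $E^2\subseteq U_n$. If $G$ is unsatisfiable and $K$ is satisfiable, then
in any completion of $(\sigma,G,K)$ the first satisfiable formula is in
position $2j+2$, so the completion is not in $T$. Therefore
$E^3\subseteq U_n$. This proves (L2).

For (L3), let $K\in U_n-E_n(\sigma)$. Descend from $K$ by substituting
constants, exactly as in Lemma~\ref{l:one}, to reach a formula
$G\in E^2-E^1$. No completion of $(\sigma,G,K)$ is $0$-certified, because
$G\notin E^1$. None is $1$-certified, because $G\in E^2$ and $K\notin E^3$.
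So none lies in $H_r$, and $(\sigma,G,K)\in A_{n,j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
The class on the right is clearly contained in PH. If $m=1$, then
(\ref{e:bh}) gives $\p^{\np[2]}\subseteq\bh=\p^{\np[1]}$, and
Theorem~\ref{t:main} applies. So let $m\geq2$, take the ladder from
Lemma~\ref{l:many}, and let $L\in\ph$.

By (\ref{e:bh}) and (\ref{e:link}), there are sets
$L_1,\dots,L_d\in\sig{2}$ and a boolean function $f$ such that
$\chi_L(x)=f(\chi_{L_1}(x),\dots,\chi_{L_d}(x))$ for all $x$. As in
Theorem~\ref{t:delta}, choose formulas $\varphi_{i,x,y}$ such that
$x\in L_i$ exactly when some $\varphi_{i,x,y}$ is unsatisfiable. Given $x$,
choose $n$, polynomial in $|x|$, such that all these formulas lie in
$\Phi_n$, and let $N=N(n)$.

A \emph{state of order $j$} is a triple $\alpha=(j,\sigma,\tau)$ with
$\sigma\in A_{n,j}$ and $\tau\in A_{N,j}$. Being a state is a coNP property.
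The only state of order $0$ is $\alpha_0=(0,\epsilon,\epsilon)$. Let $J$ be
the largest order of any state. By (L1), there are states of every order up
to $J$.

Let $g(x,\alpha)$ be the value of $f$ when its $i$th argument is the truth
value of the NP statement
\[
(\exists y)\,[\varphi_{i,x,y}\in E_n(\sigma)\cup E_N(\tau)].
\]
Suppose that $\alpha$ has order $J$. Then $J=m$, or one of $A_{n,J+1}$ and
$A_{N,J+1}$ is empty. By (\ref{e:complete}) and (L2), the set
$E_n(\sigma)\cup E_N(\tau)$ contains $U_n$ and contains no satisfiable
formula. So $g(x,\alpha)=\chi_L(x)$.

Next we define an $\fpnp$ function $\mathrm{val}$. Let
$\mathrm{val}(x,\alpha_0)=g(x,\alpha_0)$. For $\alpha$ of positive order,
run $\find(1^n)$. If it returns a circuit, use the circuit and $d$ NP
queries to compute $\chi_L(x)$, and let $\mathrm{val}(x,\alpha)$ be that
bit. If it fails, let $\mathrm{val}(x,\alpha)=g(x,\alpha)$. With
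$J'=\min\{J,m-1\}$, we claim that
\begin{equation}\label{e:val}
\mathrm{val}(x,\alpha)=\chi_L(x)\quad
\text{for every state $\alpha$ of order $J'$.}
\end{equation}
If $J<m$, this follows from the previous paragraph. If $J=m$, then
$J'=m-1$ is positive, and \find\ succeeds by Lemma~\ref{l:find}. So the
claim holds in this case too.

An \emph{alternation of length $t$} for $x$ is a sequence of states
$\alpha_0,\alpha_1,\dots,\alpha_t$, beginning with the state of order $0$,
such that the orders strictly increase and are at most $m-1$, and
$\mathrm{val}(x,\alpha_i)\neq\mathrm{val}(x,\alpha_{i-1})$ for
$1\leq i\leq t$. Let $Y_t$ be the set of $x$ that have an alternation of
length $t$. An NP machine with an NP oracle can guess an alternation and
check it. So $Y_1\supseteq\dots\supseteq Y_{m-1}$ are in $\sig{2}$.

Take a longest alternation for $x$, say of length $t$, where
$0\leq t\leq m-1$. Its last state $\alpha_t$ has order at most $J'$. If
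$\mathrm{val}(x,\alpha_t)\neq\chi_L(x)$, then by (\ref{e:val}) that order is
less than $J'$, and appending any state of order $J'$ gives a longer
alternation. Hence $\mathrm{val}(x,\alpha_t)=\chi_L(x)$, that is,
$\chi_L(x)\equiv g(x,\alpha_0)+t\pmod2$. In other words,
\[
L=\{x\mid g(x,\alpha_0)=1\}\ \sd\
\bigl(Y_1-(Y_2-(\cdots-Y_{m-1})\cdots)\bigr).
\]
The first set is a boolean combination of NP sets, so it is in
$\ptt{\np}{m}$ by (\ref{e:bh}). The second is in $\diff_{m-1}(\sig{2})$.
\end{proof}

Finally, Lemmas~\ref{l:avoid} and~\ref{l:many} have consequences that do not
depend on the level at which the collapse occurs.

\begin{corollary}
If BH has only finitely many distinct levels, then \avoid\ can be solved in
$\fpnp$. In that case $\mathrm{BPP}\subseteq\p^{\np}$, and some language in
$\mathrm{E}^{\np}$ requires circuits of size $2^n/(2n)$ for all large $n$.
\end{corollary}

\begin{proof}
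The hypothesis gives $\ptt{\np}{m}=\ptt{\np}{(m+1)}$ for some $m\geq1$, so
the two lemmas apply. The containment of BPP follows from
Theorem~\ref{t:korten}. The lower bound follows because finding a truth
table of length $2^n$ that has no circuit of size $2^n/(2n)$ reduces to
\avoid\ in time $2^{O(n)}$~\cite[Theorem~1]{Kor21}.
\end{proof}

We leave open whether, for $m\geq2$, the term $\diff_{m-1}(\sig{2})$ can be
removed from Theorem~\ref{t:general}.

\end{document}
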